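# Exact asymptotics for approximation numbers of composition operators, and a universal bound for Widom factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\varphi$ be a nonconstant holomorphic self-map of the disc with $\|\varphi\|_\infty<1$. Li, Queffélec and Rodríguez-Piazza proved that $a_n(C_\varphi)^{1/n}\to r=e^{-1/\operatorname{Cap}\varphi(\mathbb D)}$. We prove that on $H^p$, $1\le p<\infty$, the sequence $r^{-n}a_{n+1}(C_\varphi)$ itself converges, and we compute its limit. No univalence or boundary regularity is assumed. We also obtain explicit upper bounds on all their weighted Hilbert spaces, including the optimal bound $O(r^n)$ on Bergman spaces. The same construction shows that the Widom factors of all planar continua are bounded by an absolute constant.

## 1. Introduction

Let $\varphi:\mathbb D\to\mathbb D$ be holomorphic and nonconstant, with $\|\varphi\|_\infty<1$. Put $C_\varphi f=f\circ\varphi$ and $a_n(T)=\inf\{\|T-R\|:\operatorname{rank}R<n\}$. Let $K$ be the polynomial hull of $\overline{\varphi(\mathbb D)}$. The sets $K$ and $\varphi(\mathbb D)$ have the same Green capacity (see [14, §2.3]). Set
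$$r=e^{-1/\operatorname{Cap}K}.$$
For a positive, continuous, integrable weight $\omega$ on $[0,1)$, the space $H_\omega$ has norm
$$\|f\|^2=|f(0)|^2+\frac1\pi\int_{\mathbb D}|f'(z)|^2\omega(|z|)\,dA .$$
We write $w_n=\|z^n\|^2$.

### Known results

The main theorem of Li, Queffélec and Rodríguez-Piazza [14], based on Widom's work [20], states that
$$a_n(C_\varphi)=r^ne^{o(n)}\tag{1.1}$$
on every $H_\omega$ containing $\varphi$. They also prove this on $H^p$, $1\le p<\infty$. The extensions to weighted composition operators [13] and to several variables [15] remain at the level of $n$-th roots.

Finer results are known in special situations. Clifford and Dabkowski [7] computed $a_n(C_\varphi)$ on $H^2$ for affine $\varphi$. Parfenov [17] obtained strong asymptotics of Szegő type for embedding operators associated with discs and with regular curves and domains. The constant below is of that type. For the parallel polynomial problem, Szegő's theorem holds for general measures on $C^{1+}$ Jordan regions [5], and sharp Chebyshev asymptotics hold for piecewise Dini-smooth curves [16]. For a general symbol, however, $\partial K$ need not even be locally connected.

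### New results

Let $m$ be normalized arclength on $\mathbb T$, and let $\nu$ be the Green equilibrium probability measure of $K$. Its balayage onto $\mathbb T$ has density
$$\hat\nu(\xi)=\int\frac{1-|z|^2}{|\xi-z|^2}\,d\nu(z).$$
Let $\mu_\varphi$ be the image of $m$ under the boundary function of $\varphi$. Let $\mu_\varphi'$ be the density of its absolutely continuous part with respect to $\nu$. Define
$$S(\varphi)=\exp\Big(\int_{\mathbb T}\hat\nu\log\hat\nu\,dm+\int\log\mu_\varphi'\,d\nu\Big)\in[0,\infty).$$

**Theorem 1.** *For every nonconstant $\varphi$ with $\|\varphi\|_\infty<1$ and every $1\le p<\infty$,*
$$\lim_{n\to\infty}\frac{a_{n+1}(C_\varphi:H^p\to H^p)}{r^n}=S(\varphi)^{1/p}.$$
*The limit is also the infimum of the sequence.*

Thus $a_n=O(r^n)$ always, and $a_n\asymp r^n$ if and only if $\log\mu'_\varphi\in L^1(\nu)$. For $\varphi(z)=az+b$ with $a,b>0$, the formula gives $S(\varphi)=1/(1-bc)$, where $c$ is the hyperbolic centre of $K$. This agrees with [7].

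On the other spaces of [14] we prove upper bounds, and do not claim that a limit exists.

**Theorem 2.** *Let $\varphi\in H_\omega$ be nonconstant with $\|\varphi\|_\infty<1$.*

*(a) There are a constant $C$ and an integer $j\ge1$ such that $a_n(C_\varphi)\le C\,n\,w_{jn}^{-1/2}\,r^n$ on $H_\omega$.*

*(b) Let $\omega(\rho)=(1-\rho^2)^\alpha$. Suppose that $\alpha\ge1$ (the Hardy and all standard Bergman spaces), or that $\alpha\ge0$ and $\varphi$ has bounded valence. Then $a_n(C_\varphi)\le Cr^n$.*

The order in (b) is attained by $\varphi(z)=rz$. The lower bound in (1.1) cannot be improved for general symbols; see the remark in §5.

**Theorem 3.** *There is an absolute constant $C$ such that, for every continuum $E\subset\mathbb C$ and every $n\geq1$, some monic polynomial $Q$ of degree $n$ satisfies*
$$\max_E|Q|\le C\operatorname{cap}(E)^n,$$
*where $\operatorname{cap}$ is logarithmic capacity.*

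This answers the question, going back to Pommerenke, whether a continuum has bounded Widom factors; see [6, §3] and [19]. The best previous bounds were $O(\log n)$ for general continua, and $O(1)$ under regularity assumptions such as being a quasidisc or a quasiconformal arc [2, 3].

**Method.** All three theorems follow from a construction of small Blaschke products (Proposition 7). We correct an approximate solution by a $\bar\partial$-equation, as Hedenmalm and Wennman [11] do in a smooth setting. We pass from $L^2$ to $L^\infty$ by duality, as in [5]. The link between widths and Blaschke products is due to Fisher, Micchelli and Stessin [8, 9]. The new ingredient is the weight in the $\bar\partial$-estimate. It solves an obstacle problem whose cost is controlled, for every continuum, by Hardy's inequality.

## 2. Level curves

In §§2–4, $K\subset\mathbb D$ is any nondegenerate continuum with connected complement and $0\in K$. Put
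$$L=1/\operatorname{Cap}K,\qquad r=e^{-L},\qquad \ell=\min(1,L),\qquad \mathcal E(f)=\int_{\mathbb D}|\nabla f|^2dA .$$
In these sections, constants $C$ and the constants in $\asymp$ are absolute. Subscripts indicate dependence on parameters.

Let $\Phi$ map $\mathbb D\setminus K$ conformally onto $\{1<|w|<e^L\}$, with $\mathbb T$ corresponding to the outer circle. By reflection, $\Phi^{-1}$ extends univalently to $\{1<|w|<e^{2L}\}$. Write
$$\psi(s)=\Phi^{-1}(e^s),\qquad s=x+iy,\quad 0<x<2L,$$
with $y$ taken modulo $2\pi$. Put $g=\log|\Phi|$, extended by $0$ on $K$. This function is continuous and subharmonic, and $L-g$ is the Green potential of $\nu$.

The set $U_t=\{g<t\}$ is a Jordan domain with analytic boundary $\Gamma_t$. Let $\nu_t$ be the image of $dy/2\pi$ under $y\mapsto\psi(t+iy)$. Then $\Delta(g-t)_+=2\pi\nu_t$. The measure $\nu$ is the image of $dy/2\pi$ under the boundary values $\psi(iy)$, and $\nu_t\to\nu$ weakly.

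From now on $0<t\le\ell/8$, and $d(z)=\operatorname{dist}(z,\Gamma_{4t})$. Koebe's theorems give
$$\Big|\frac{\psi''}{\psi'}(s)\Big|\le\frac4{\min(x,2L-x,1)},\qquad \operatorname{dist}(\psi(t+iy),K)\ge\frac t4|\psi'(t+iy)|,\tag{2.1}$$
$$d(\psi(s))\asymp t|\psi'(s)|\asymp t|\psi'(t+iy)|\qquad(t/2\le x\le3t).\tag{2.2}$$

Call $y$ *flat* if $\psi'$ has a finite nonzero nontangential limit $\psi'(iy)$ and
$$g\big(\psi(iy)+\psi'(iy)\zeta\big)=(\operatorname{Re}\zeta)_++o(|\zeta|)\qquad(\zeta\to0).\tag{2.3}$$
Call $K$ *flat* if almost every $y$ is flat. We show in §5 that $S(\varphi)>0$ forces flatness.

### Hardy's inequality

For a bounded simply connected domain $U$ and $f\in W^{1,2}_0(U)$, Ancona's inequality [1] states that $\|f/\operatorname{dist}(\cdot,\partial U)\|_2\le4\|\nabla f\|_2$. Let $\chi=\min\{1,(3-g/t)_+\}$. Applying the inequality in $U_{4t}$ to $\chi f$, with $f$ real and Lipschitz, gives
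$$\|\chi f/d\|_2\le4\|\chi\nabla f\|_2+\frac4t\Big(\int_{2t}^{3t}\!\!\int_0^{2\pi}(f\circ\psi)^2\,dy\,dx\Big)^{1/2}.\tag{2.4}$$
In particular,
$$\int\chi^2d^{-2}\,dA\le C/t.\tag{2.5}$$
In the last integral of (2.4), compare $f(\psi(x+iy))$ with $f(\psi(t+iy))$ by integrating the $x$-derivative. This gives
$$\int_{U_{2t}}\frac{f^2}{d^2}\,dA\le C\int_{U_{3t}}|\nabla f|^2dA+\frac Ct\int f^2d\nu_t.\tag{2.6}$$

### A weight of small energy

Put $b=-\log|\Phi'|$, so that $b(\psi(s))=\log|\psi'(s)|-x$. Each level curve has turning number one, so $\psi''/\psi'-1$ has mean zero in $y$. Hence $b$ has zero flux through the level curves.

Let $h=h_t$ be the continuous function that equals $b$ outside $U_t$ and is harmonic in $U_t$. For $\zeta\in K$, let $D_\zeta\subset U_t$ be the disc with centre $\zeta$ and radius
$$\varrho(\zeta)=\tfrac12\min\Big\{\operatorname{dist}(\zeta,\Gamma_t),\ t\max_y|\psi'(t+iy)|\Big\}.$$
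By (2.1), $\sup_K\varrho\to0$ as $t\to0$.

**Lemma 4.** *For $\zeta\in K$ we have $te^{h}\le C\varrho(\zeta)$ on $D_\zeta$.*

*Proof.* The function $\log d$ is superharmonic in $U_{4t}$, being an infimum of harmonic functions. By (2.2), $te^h\le Cd$ on $\Gamma_t$, and hence in $U_t$.

Let $z'\in\Gamma_t$ be nearest to $\zeta$. By (2.1) and (2.2), $d(z')\le C|z'-\zeta|$. Therefore $d\le C\operatorname{dist}(\zeta,\Gamma_t)$ on $D_\zeta$. Finally, $e^h\le\max_y|\psi'(t+iy)|$ in $U_t$ by the maximum principle. ∎

**Lemma 5.** *We always have $t\,\mathcal E(h)\le C$. If $K$ is flat, then $t\,\mathcal E(h)\to0$ as $t\to0$.*

*Proof. The exterior part.* By conformal invariance,
$$t\int_{t/2<g<L}|\nabla b|^2dA=t\int_{t/2}^L\int_0^{2\pi}\Big|\frac{\psi''}{\psi'}-1\Big|^2dy\,dx.\tag{2.7}$$
By (2.1), the range $x\le\ell$ contributes at most $C$. If $L>1$, write $\psi''/\psi'-1=\sum_{j\ne0}c_je^{js}$. This function is bounded by $5$ on the lines $x=1$ and $x=2L-1$. By Parseval's identity, the range $1\le x\le L$ therefore contributes at most $Ct$. So (2.7) is bounded by an absolute constant.

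At a flat $y$, Cauchy's estimate gives $x\,\psi''/\psi'(x+iy)\to0$ as $x\to0$. For flat $K$, (2.7) thus tends to $0$ by dominated convergence.

*The interior part.* Put $\tilde b=\log(d/t)$. Then $|\nabla\tilde b|\le1/d$, and $|\tilde b-b|\le C$ where $t/2\le g\le3t$. For $M\ge0$ apply (2.4) to
$$f=\min\{1,e^{(|\tilde b|-M)/8}\}.$$
Since $|\nabla f|\le f/(8d)$, the gradient term is absorbed by the left side. We obtain
$$t\int_{U_t\cap\{|\tilde b|\ge M\}}\frac{dA}{d^2}\le\frac Ct\int_{2t}^{3t}\!\!\int_0^{2\pi}\min\{1,e^{(|b\circ\psi|-M)/4}\}\,dy\,dx.\tag{2.8}$$

Let $T_M$ denote truncation to $[-M,M]$, let $\xi$ be a real smooth function on $\mathbb C$, and put $\chi_1=(2g/t-1)_+$. On $U_t$ consider
$$\chi_1b+(1-\chi_1)\big(\xi+\tilde b-T_M\tilde b\big).$$
This function equals $h$ on $\Gamma_t$. Where $t/2\le g\le t$ we have
$$|b-\xi-\tilde b+T_M\tilde b|\le|T_Mb-\xi|+C\mathbf 1_{\{|b|\ge M-C\}}.$$
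By Dirichlet's principle, $t\int_{U_t}|\nabla h|^2dA$ is at most a constant times the sum of (2.7), (2.8), $t\,\mathcal E(\xi)$ and
$$\frac1t\int_{t/2}^t\int_0^{2\pi}\Big(|T_Mb-\xi|^2+\mathbf 1_{\{|b|\ge M-C\}}\Big)\circ\psi\;dy\,dx.$$
Taking $M=0$ and $\xi=0$ proves the first assertion.

Now let $K$ be flat. Then $b(\psi(x+iy))\to b^*(y)=\log|\psi'(iy)|$ for almost every $y$. By (2.3),
$$e^{-b^*(y)}=\limsup_{z\to z_0}\frac{g(z)}{|z-z_0|},\qquad z_0=\psi(iy).$$
So $b^*(y)$ is a Borel function of the point $\psi(iy)$. Consequently $T_Mb^*$ can be approximated in $L^2(dy)$ by functions $\xi(\psi(iy))$ with $\xi$ smooth. Letting $t\to0$ and then optimizing over $\xi$, we get
$$\limsup_{t\to0}t\,\mathcal E(h)\le C\int_0^{2\pi}\min\{1,e^{(|b^*|-M)/4}\}\,dy.$$
The right side tends to $0$ as $M\to\infty$. ∎

## 3. A $\bar\partial$-estimate

The next lemma combines Hörmander's argument [12] with (2.6). Put $G=U_{3L/2}$.

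**Lemma 6.** *Let $a>0$, and let $\phi$ be subharmonic near $\overline G$ with $\Delta\phi\ge(a/t)\nu_t$. Let $\beta\in L^2$ be supported in $\overline{U_{3t/2}}$. Then $\bar\partial u=\beta$ has a solution in $G$ with*
$$\int_G|u|^2e^{-2\phi}dA\le C_a\int d^2|\beta|^2e^{-2\phi}dA,$$
*provided the right side is finite.*

*Proof.* Let $\phi_\epsilon\downarrow\phi$ be radial mollifications. Put $T=\bar\partial+\bar\partial\phi_\epsilon$, with formal adjoint $T^*=-\partial+\partial\phi_\epsilon$. For $\xi\in C_c^\infty(G)$,
$$\|T^*\xi\|_2^2=\|T\xi\|_2^2+\tfrac12\int|\xi|^2\Delta\phi_\epsilon,\qquad \partial|\xi|^2=\xi\,\overline{T\xi}-\bar\xi\,T^*\xi.$$
The second identity gives $|\nabla|\xi||\le|T\xi|+|T^*\xi|$. Hence
$$4\|T^*\xi\|_2^2\ge\int|\nabla|\xi||^2+\int|\xi|^2\Delta\phi_\epsilon.$$
Apply (2.6) to the translates of $|\xi|$ and average against the mollifier. For small $\epsilon$ this yields
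$$\int_{U_{3t/2}}|\xi|^2d^{-2}dA\le C_a\|T^*\xi\|_2^2 .$$
Therefore $|\langle\beta e^{-\phi_\epsilon},\xi\rangle|\le C_a\|d\beta e^{-\phi}\|_2\|T^*\xi\|_2$.

By Hahn–Banach there is $u_\epsilon$ with $T(u_\epsilon e^{-\phi_\epsilon})=\beta e^{-\phi_\epsilon}$, that is, $\bar\partial u_\epsilon=\beta$, and with $\|u_\epsilon e^{-\phi_\epsilon}\|_2\le C_a\|d\beta e^{-\phi}\|_2$. Take a weak $L^2(G)$ limit and use monotone convergence. ∎

## 4. Small Blaschke products

In this section $q$ is a real Lipschitz function with compact support in $\mathbb D$. Put
$$\operatorname{osc}_tq=\sup\{|q(z)-q(\zeta)|:\zeta\in K,\ z\in D_\zeta\}.$$

**Proposition 7.** *(a) Given $A\ge1$, there are $a$, $n_0$ and $C_{A,\ell}$, depending only on $A$ and $\ell$, with the following property. Let $n\ge n_0$ and $t=a/n$, and suppose that $t\,\mathcal E(q)\le A$ and $\operatorname{osc}_tq\le A$. Then some Blaschke product $B$ of degree $n$, with all zeros in $U_{L/2}$, satisfies*
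$$|B|\le C_{A,\ell}\,r^n\exp\Big(q-\int q\,d\nu_t\Big)\quad\text{on }K.$$

*(b) There is a constant $C_K$ such that, for each fixed $q$, there are Blaschke products $B_n$ of degree $n$ with*
$$|B_n|\le(C_K+o(1))\,r^n\exp\Big(q-\int q\,d\nu\Big)\quad\text{uniformly on }K.$$
*If $K$ is flat, one can take $C_K=1$.*

*Proof.* Fix parameters $a>0$, $0<\varepsilon\le1/2$ and $N\ge2$. Let $t=a/n$, with $n$ so large that $t\le\ell/8$ and $(N+1)t\le L$. Put
$$\delta=t\,\mathcal E(h)+t\,\mathcal E(q).$$
Let $\mu$ be an arbitrary probability measure on $K$. In Steps 1–4 we construct a holomorphic function that is small in $L^2(\mu)$, with bounds independent of $\mu$.

**Step 1: smoothing $\mu$.** Define
$$\theta_\zeta(z)=\Big(1-\frac{|z-\zeta|}{\varrho(\zeta)}\Big)_+,\qquad\sigma=\frac1t\int\theta_\zeta^2\,d\mu(\zeta).$$
Then $\sigma$ is Lipschitz and compactly supported in $U_t$. Since $\mathcal E(\theta_\zeta)=\pi$, Cauchy–Schwarz gives
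$$\int_0^\infty\mathcal E\big(\log(1+\lambda\sigma)\big)\frac{d\lambda}{\lambda^2}=\int_{\sigma>0}\frac{|\nabla\sigma|^2}{\sigma}\,dA\le\frac{4\pi}t.$$
So we can choose $\lambda\in[\varepsilon^2,\varepsilon]$ with $t\,\mathcal E(\log(1+\lambda\sigma))\le4\pi\lambda/\log(1/\varepsilon)$. Put
$$k_0=q-\tfrac12\log(1+\lambda\sigma),\qquad\delta'=\delta+\frac\lambda{\log(1/\varepsilon)}.$$

**Step 2: the obstacle problem.** Minimize
$$J(k)=\mathcal E(h+k)+\pi n\int(q-k)\,d\nu_t$$
over real $k\in\mathbb R+W_0^{1,2}(\mathbb D)$ with $k\le k_0$ almost everywhere in $U_t$.

For such $k$ the trace satisfies $k\le q$ on $\Gamma_t$, so both terms of $J$ are nonnegative. The first term controls the $W_0^{1,2}$ component of $k$, and the second then controls the constant. Hence a minimizer $k$ exists. From $J(k)\le J(k_0)\le C\delta'/t$ we obtain
$$t\,\mathcal E(k)\le C\delta',\qquad\|q-k\|_{L^1(\nu_t)}\le C\delta'/a.\tag{4.1}$$
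Subtracting a nonnegative test function from $k$ is an admissible variation. Therefore
$$\Delta(h+k)\ge-\tfrac{\pi n}2\,\nu_t.\tag{4.2}$$
Variations that vanish on $\overline{U_t}$ and are constant near $\mathbb T$ are admissible with either sign. So $h+k$ is harmonic with zero flux in $\{t<g<L\}$. The same then holds for $k$.

For real $v\in L^1(\nu_t)$, let $c_j$ be the Fourier coefficients of $y\mapsto v(\psi(t+iy))$, and define
$$\Lambda v(\psi(s))=c_0-\sum_{j\ne0}\frac{c_j\,e^{j(s-L)}}{\sinh j(L-t)}\qquad(t<x<2L-t).$$
This function is holomorphic. Its real part has boundary values $v$ on $\Gamma_t$ and equals $\int v\,d\nu_t$ on $\mathbb T$. On the ring $\mathcal R=\{L/2\le g\le L\}$,
$$|\Lambda v|\le C_\ell\|v\|_{L^1(\nu_t)}.\tag{4.3}$$

Since $k$ has zero flux and is constant on $\mathbb T$, we have $k=\operatorname{Re}\Lambda k$ in $\{t<g<L\}$. Use this formula to extend $k$ past $\mathbb T$. By (4.2),
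$$\phi=h+k+\tfrac n2(g-t)_+$$
agrees almost everywhere with a function that is subharmonic near $\overline G$, and $\Delta\phi\ge n\nu_t$. So Lemma 6 applies to $\phi$.

**Step 3: an approximate solution.** We shall cut off $\Phi^ne^{\Lambda k}$ near $\Gamma_t$, first continuing it inward where $\Gamma_t$ is nearly straight.

Let $Y$ be the closed set of those $y$ such that, whenever $|y'-y|\le t$:

- the open disc of radius $2Nt|\psi'(t+iy')|$, internally tangent to $\Gamma_t$ at $\psi(t+iy')$, lies in $U_t$;
- $t\,|\psi''/\psi'|(t+iy')\le N^{-2}$.

The set $Y$ may be empty. Write $|Y^c|$ for the measure of its complement in $[0,2\pi)$. We claim that
$$K\text{ flat}\quad\Longrightarrow\quad|Y^c|\to0\ \text{ as }t\to0,\text{ for fixed }N.\tag{4.4}$$
Indeed, at a flat $y$ the functions $\zeta\mapsto t^{-1}g(\psi(iy)+t\psi'(iy)\zeta)$ converge to $(\operatorname{Re}\zeta)_+$ locally uniformly in $\mathbb C$. By harmonicity their derivatives converge locally uniformly in the right half-plane. So on any fixed large square, the rescaled $U_t$ is the region to the left of a single graph, which tends in $C^2$ to the line $\operatorname{Re}\zeta=1$. This gives the first condition for small $t$. The second follows from Cauchy's estimate. Thus every flat $y$ lies in $Y$ for small $t$, which proves (4.4).

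On $\Sigma=\{s:(1-N)t<x\le t,\ \operatorname{dist}(y,Y)<t\}$ use normal coordinates:
$$\tilde\psi(s)=\psi(t+iy)+(x-t)\psi'(t+iy).$$
By the disc condition, $\tilde\psi(s)\in\overline{U_t}$, and $\psi(t+iy)$ is its unique nearest point on $\Gamma_t$. Hence $\tilde\psi$ is injective. By the second condition,
$$|\bar\partial\tilde\psi|+|\partial\tilde\psi-\psi'(t+iy)|\le N^{-1}|\psi'(t+iy)|.\tag{4.5}$$
So $\tilde\psi$ is a diffeomorphism onto its image and changes Dirichlet integrals by bounded factors. For $x>t$ put $\tilde\psi=\psi$.

Define $\kappa=(\Lambda k)\circ\psi$ for $x>t$. On $\Sigma$ define
$$\kappa(s)=k(\tilde\psi(s))+\min\big\{0,\,h(\tilde\psi(s))-h(\psi(t+iy))\big\}+i\operatorname{Im}\Lambda k\big(\psi(2t-x+iy)\big).$$
The traces of the two definitions agree on $x=t$, and $\operatorname{Re}\kappa$ is bounded above for $x\le L$. Define the cutoff
$$\Theta(s)=\max\Big\{\min\big\{1,(\tfrac{2x}t-2)_+\big\},\ \big(1-\tfrac{\operatorname{dist}(y,Y)}t\big)_+\min\big\{1,(\tfrac xt+N-1)_+\big\}\Big\}.$$
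Finally set
$$f(\tilde\psi(s))=\Theta(s)\,e^{ns+\kappa(s)},$$
and $f=0$ on the rest of $G$.

The Lipschitz function $\Theta$ vanishes on the inner boundary of the coordinate region, so $f\in W^{1,2}(G)$. Moreover,
$$f=\Phi^ne^{\Lambda k}\ \text{ where }g\ge3t/2,\qquad|f|\le e^{a+q}\ \text{ a.e. in }U_t.\tag{4.6}$$

We now estimate $\bar\partial f$. In the coordinate region with $x\le3t/2$, the definitions and (2.2) give
$$d\le C(t+|x|)\,|\psi'(t+iy)|,\qquad|e^{\kappa}|e^{-\phi}\le\frac C{|\psi'(t+iy)|},\qquad(t+|x|)^2e^{2nx}\le C_at^2e^{nx}.$$
Together with (4.5), these yield
$$\int d^2|\bar\partial f|^2e^{-2\phi}dA\le C_at^2\iint_{x\le3t/2}e^{nx}\Big(|\nabla\Theta|^2+\mathbf 1_\Sigma\big(n^2N^{-2}+|\nabla\kappa|^2\big)\Big)dx\,dy.$$
The three terms are bounded as follows.

- We have $|\nabla\Theta|\le C/t$, and $\nabla\Theta=0$ almost everywhere on $\{y\in Y,\ x>(2-N)t\}$. The first term contributes at most $C_at(|Y^c|+e^{-aN})$.
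- The second term contributes at most $C_atN^{-2}$.
- On $\Sigma$ we have $|\partial_yh(\psi(t+iy))|\le N^{-2}/t$. Also $|\nabla\operatorname{Im}\Lambda k|=|\nabla k|$ outside $\overline{U_t}$. The third term contributes at most $C_at\,(t\mathcal E(k)+t\mathcal E(h)+N^{-4})$.

Put $\gamma=|Y^c|+N^{-2}$. By (4.1) and Lemma 6, there is $u$ such that $P=f-u$ is holomorphic in $G$ and
$$\int_G|u|^2e^{-2\phi}dA\le C_a\,t\,(\gamma+\delta').\tag{4.7}$$

**Step 4: bounds for $P$.** Let $\mu^*$ be the probability measure on $U_t$ with density
$$\int\frac{6\,\theta_\zeta^2}{\pi\varrho(\zeta)^2}\,d\mu(\zeta).$$
By the sub-mean-value inequality,
$$\|Pe^{-q}\|_{L^2(\mu)}\le e^{\operatorname{osc}_tq}\,\|Pe^{-q}\|_{L^2(\mu^*)}.$$
By Lemma 4, the density of $\mu^*$ is at most $Ct^{-1}\sigma e^{-2h}$. The constraint $k\le k_0$ gives $\lambda\sigma e^{-2q}\le e^{-2k}$ in $U_t$. Hence
$$\|ue^{-q}\|^2_{L^2(\mu^*)}\le\frac C{\lambda t}\int_G|u|^2e^{-2\phi}dA.$$
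Using (4.6), (4.7) and $\lambda\ge\varepsilon^2$, we conclude that
$$\|Pe^{-q}\|_{L^2(\mu)}\le W:=e^{\operatorname{osc}_tq}\Big[e^a+C_a\Big(\frac{\gamma+\delta}{\varepsilon^2}+\frac1{\log(1/\varepsilon)}\Big)^{1/2}\Big].\tag{4.8}$$

Where $g>3t/2$, the function $u$ is holomorphic, and $e^{-2\phi}dA\ge e^{-2k-nx}dx\,dy$. Apply the sub-mean-value inequality to $u\Phi^{-n}e^{-\Lambda k}$ on $s$-discs of radius $\ell/4$. With (4.7), (4.1) and (4.3), this gives on $\mathcal R$
$$P=\Phi^ne^{\Lambda q}\,e^{E_1}(1+E_2),\qquad|E_1|\le C_\ell\frac{\delta+\varepsilon}a,\qquad|E_2|^2\le C_{a,\ell}(1+\delta)e^{-nL/4}.\tag{4.9}$$
Here $E_1=\Lambda(k-q)$ and $E_2=-u\Phi^{-n}e^{-\Lambda k}$.

**Step 5: duality.** Let $0<\eta<1$, and suppose the bounds in (4.9) force $|e^{E_1}(1+E_2)-1|\le\eta$. Then, for every $\mu$, our function $P$ belongs to the convex set
$$\mathcal P=\{P\text{ holomorphic in }G:\ |P\Phi^{-n}e^{-\Lambda q}-1|\le\eta\text{ on }\mathcal R\}.$$
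Neither $\mathcal P$ nor $W$ depends on $\mu$.

We claim that some $P\in\mathcal P$ satisfies $|P|e^{-q}<W+\eta$ on all of $K$. If not, the convex set
$$\{v\in C(K,\mathbb R):v\ge|P|^2e^{-2q}\text{ for some }P\in\mathcal P\}$$
is disjoint from the open convex set $\{v:\max v<(W+\eta)^2\}$. A separating functional is positive, so it can be normalized to a probability measure $\mu$. Then $\|Pe^{-q}\|_{L^2(\mu)}\ge W+\eta$ for all $P\in\mathcal P$, contradicting (4.8).

By the argument principle, this $P$ has exactly $n$ zeros in $\overline{\mathbb D}$, all in $U_{L/2}$. Let $B$ be the Blaschke product with these zeros. On $\mathbb T$ we have $|P/B|\ge(1-\eta)r^{-n}\exp\int q\,d\nu_t$. Since $P/B$ has no zeros, the same bound holds in $\mathbb D$. Thus
$$|B|\le\frac{W+\eta}{1-\eta}\,r^n\exp\Big(q-\int q\,d\nu_t\Big)\quad\text{on }K.\tag{4.10}$$

**Step 6: choice of parameters.** For (a), take $\varepsilon=\eta=1/2$ and $N=2$. Then $\gamma\le C$, and $\delta\le C+A$ by Lemma 5. Choose $a$ so large that $|E_1|\le1/10$, and then $n_0$ so large that $|E_2|\le1/10$. Now (4.10) gives (a).

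For fixed $q$ we have $t\,\mathcal E(q)\to0$, $\operatorname{osc}_tq\to0$ and $\int q\,d\nu_t\to\int q\,d\nu$. So (a) with $A=1$ gives the first assertion of (b).

Suppose finally that $K$ is flat. By Lemma 5 and (4.4), $\delta\to0$ and $\gamma\to N^{-2}$ as $n\to\infty$. Given $\eta$, choose in this order $a$ small, $\varepsilon$ small, $N$ large and $n$ large. Then $W\le1+\eta$ and the hypothesis of Step 5 holds. Since $\eta$ is arbitrary, (4.10) gives (b) with $C_K=1$. ∎

## 5. Proof of Theorem 1

Let $K$ again be the hull of $\overline{\varphi(\mathbb D)}$. Disc automorphisms transport $K$, $\nu$, $\mu_\varphi$ and Blaschke products, and they preserve $r$ and flatness. So Proposition 7(b) holds without the assumption $0\in K$. From now on constants may depend on $\varphi$ and on the space.

### The Szegő condition forces flatness

We use two classical facts.

**(F1)** (Beurling; see [4] and [10, Ch. VI].) Let $\varpi_1,\varpi_2$ be harmonic measures of two disjoint simply connected domains, and let $z$ be a common boundary point. Then
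$$\varpi_1(D(z,\epsilon))\,\varpi_2(D(z,\epsilon))=O(\epsilon^2).$$

**(F2)** (McMillan, Makarov, Pommerenke; see [18, Ch. 6].) For every conformal map $F$ of $\mathbb D$ there is a set $Z$ of zero length with the following property. For almost every $\xi\in\mathbb T$, either $F(\xi)\in Z$, or $F'$ has a finite nonzero nontangential limit at $\xi$. In the second case $F(\mathbb D)$ contains an open triangle with vertex $F(\xi)$.

**Lemma 8.** *If $\nu\ll\mu_\varphi$, then $K$ is flat.*

*Proof.* The first part follows the method of [4]. Let $\Omega$ be the component of $\operatorname{int}K$ containing $\varphi(\mathbb D)$. It is simply connected, and $\partial K\subset\partial\Omega$. Let $\varpi$ be its harmonic measure at $\varphi(0)$.

If $v\ge0$ is continuous on $\overline\Omega$ and harmonic in $\Omega$, then
$$\int_{\partial\Omega}v\,d\mu_\varphi\le\int v\,d\mu_\varphi=v(\varphi(0))=\int v\,d\varpi .$$
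Thus $\mu_\varphi|_{\partial\Omega}\le\varpi$, and so $\nu\ll\varpi$.

By reflection, $\psi$ differs from a Riemann map of $\widehat{\mathbb C}\setminus K$ by a change of variable that is conformal across the boundary. Hence $\nu$ is comparable to exterior harmonic measure, and (F2) applies to $\psi$.

By differentiation of measures, $\nu(D(z,\epsilon))=O(\varpi(D(z,\epsilon)))$ for $\nu$-almost every $z$. By (F1), $\nu(D(z,\epsilon))=O(\epsilon)$ at those points. So $\nu$ vanishes on sets of zero length. Now apply (F2) to both domains and use $\nu\ll\varpi$. For almost every $y$, the limit $\psi'(iy)$ is finite and nonzero, and $\psi(iy)$ is the vertex of a triangle in $\Omega$.

Fix such a $y$ and use the coordinate $\zeta$ of (2.3). In each sector $|\arg\zeta|\le\pi/2-\epsilon$, the angular derivative gives $g=\operatorname{Re}\zeta+o(|\zeta|)$. The triangle therefore lies in the left half-plane. So $g$ vanishes on a segment from $0$ with direction in $(\pi/2,3\pi/2)$.

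This segment and the rays $\arg\zeta=\pm(\pi/2-\epsilon)$ bound two sectors. Their openings are at most some $\vartheta<\pi$, independent of small $\epsilon$. On their sides $g\le2\epsilon|\zeta|$ near $0$. Rotate either sector so that the positive axis bisects it, and fix $1<\beta<\pi/\vartheta$. The maximum principle in a small truncated sector gives
$$g\le\frac{2\epsilon}{\cos(\vartheta/2)}\operatorname{Re}\zeta+C_\epsilon\operatorname{Re}\zeta^\beta .$$
Letting $\zeta\to0$ and then $\epsilon\to0$ proves (2.3). ∎

Let $O$ be the outer function with $|O|^p=\hat\nu$ on $\mathbb T$. Both $O$ and $1/O$ are bounded, and $\|O\|_p=1$. Write $\mathsf P$ for the Poisson integral, so that
$$\int\mathsf P[v]\,d\nu=\int_{\mathbb T}v\,\hat\nu\,dm.\tag{5.1}$$
Put $\tilde\mu=|O|^p\mu_\varphi$, and let $\tilde\mu'$ be its density with respect to $\nu$. By (5.1),
$$S:=S(\varphi)=\exp\int\log\tilde\mu'\,d\nu.$$

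### The lower bound

This is the Borsuk argument of [8]. Let $R$ have rank at most $n$.

A nonzero polynomial $Q$ of degree at most $n$ factors as $B_QQ^\circ$. Here $B_Q$ is a Blaschke product of degree at most $n$, and $Q^\circ$ is the unique polynomial without zeros in $\mathbb D$ such that $Q^\circ(0)>0$ and $|Q^\circ|=|Q|$ on $\mathbb T$. By uniqueness and Hurwitz's theorem, $Q^\circ$ depends continuously on $Q$. So $Q\mapsto B_Q$ is an odd continuous map from a sphere of dimension $2n+1$ into $H^p$. By the Borsuk–Ulam theorem, $R(OB)=0$ for some $B=B_Q$.

The Green potential of $\nu$ is at most $L=\log(1/r)$, so $\int\log|B|\,d\nu\ge-nL$. By Jensen's inequality,
$$\|C_\varphi-R\|^p\ge\int|B|^pd\tilde\mu\ge\exp\int\log\big(|B|^p\tilde\mu'\big)\,d\nu\ge Sr^{np}.$$
Thus $a_{n+1}(C_\varphi)\ge S^{1/p}r^n$ for every $n\geq0$.

### The upper bound

Given $\epsilon>0$, there is a real $q\in C_c^\infty(\mathbb D)$ with
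$$\int q\,d\nu=0,\qquad\|e^{pq}\tilde\mu-S\nu\|\le\epsilon\quad\text{in total variation}.\tag{5.2}$$
To see this, put $v_j=-j$ on a $\nu$-null set carrying the singular part of $\tilde\mu$, and $v_j=-T_j(\log\tilde\mu')$ elsewhere. Then $e^{v_j}\tilde\mu\to\mathbf 1_{\{\tilde\mu'>0\}}\nu$ in total variation, and $\exp(-\int v_j\,d\nu)\to S$. Note that $S\mathbf 1_{\{\tilde\mu'>0\}}\nu=S\nu$. For large $j$, approximate $v_j/p$ by smooth functions, boundedly and $(\tilde\mu+\nu)$-almost everywhere. Subtract the $\nu$-mean and cut off away from $K$. This gives (5.2).

Apply Proposition 7(b) to $q-j\operatorname{dist}(\cdot,\mathbb C\setminus K)$ for $j=1,2,\dots$. All these functions have $\nu$-mean zero. A diagonal choice gives Blaschke products $B_n$ of degree $n$ with
$$r^{-n}|B_n|\le(C_K+o(1))e^q\ \text{ on }K,\qquad r^{-n}B_n\to0\ \text{ in }\varphi(\mathbb D).\tag{5.3}$$

For $f\in H^p$ define
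$$k_f=O\,\mathsf P\Big[\frac f{OB_n}\Big],\qquad V_nf=B_nk_f-\frac1{\pi z}*\big(\mathbf 1_{\varphi(\mathbb D)}B_n\,\bar\partial k_f\big).$$
The function $V_nf$ is continuous in $\mathbb D$ and holomorphic in $\varphi(\mathbb D)$. So $f\mapsto(V_nf)\circ\varphi$ is a bounded operator on $H^p$.

If $f\in B_nH^p$, then $k_f=f/B_n$ and $V_nf=f$. Hence this operator differs from $C_\varphi$ by an operator of rank at most $n$, and
$$a_{n+1}(C_\varphi)\le\sup_{\|f\|_p\le1}\|V_nf\|_{L^p(\mu_\varphi)}.$$

For $\|f\|_p\le1$, the functions $\bar\partial k_f$ and $\mathsf P[|f/O|^p]$ are bounded on $K$ by a constant independent of $f$, $n$ and $\epsilon$. By (5.3), $r^{-n}B_n\to0$ in $L^3(\varphi(\mathbb D),dA)$. By Hölder's inequality, the convolution term in $V_nf$ is therefore uniformly $o(r^n)$.

For the main term, Jensen's inequality and (5.1)–(5.3) give
$$r^{-np}\int|B_nk_f|^pd\mu_\varphi\le(C_K+o(1))^p\int\mathsf P\big[|f/O|^p\big]e^{pq}\,d\tilde\mu\le(C_K+o(1))^p(S+C\epsilon).$$
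Thus $\limsup r^{-n}a_{n+1}(C_\varphi)\le C_KS^{1/p}$.

If $S=0$, this finishes the proof. If $S>0$, then $\mu_\varphi'>0$ $\nu$-almost everywhere, so $\nu\ll\mu_\varphi$. By Lemma 8, $K$ is flat, and we may take $C_K=1$. ∎

**Remark.** When $S=0$, the ratio $a_{n+1}/r^n$ can decay faster than any prescribed subexponential rate. Given $\epsilon_n\downarrow0$, choose a continuous $v\ge0$ on $\mathbb T$ with $v(1)=0$ and $m\{v<\epsilon_n\}\le e^{-n}$. Let $F$ be outer with modulus $e^{-v}$, and put
$$\varphi(z)=\tfrac12F(z)\exp\Big(-\frac{1+z}{1-z}\Big).$$
Let $z\to1$ along the horocycle $\operatorname{Re}\frac{1+z}{1-z}=c$. Then $|\varphi|\to e^{-c}/2$, while $\arg\varphi$ is unbounded because $\arg F$ grows at most logarithmically. So $K=\frac12\overline{\mathbb D}$ and $r=1/2$. Restricting $C_\varphi$ to $z^nH^2$ gives, on $H^2$,
$$a_{n+1}(C_\varphi)\le C\|\varphi^n\|_2\le Cr^n\big(e^{-n\epsilon_n}+e^{-n/2}\big).$$

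## 6. Proof of Theorem 2

Let $B$ be a Blaschke product of degree $n$ whose zeros lie in a fixed compact subset of $\mathbb D$. There are $\rho_0\in(\|\varphi\|_\infty,1)$ and an integer $j$, independent of $n$, such that $|B(z)|\ge|z|^{jn}$ for $\rho_0\le|z|<1$.

Consider those $f\in H_\omega$ for which $f(\varphi(0))=0$ and $f'/B$ is holomorphic. They form a closed subspace of codimension at most $n+1$. For such $f$ and $\rho_0\le\rho<1$, Cauchy's formula gives
$$\rho^{2jn}\max_K|f'/B|^2\le C\int_{\mathbb T}|f'(\rho\xi)|^2dm(\xi).$$
Integrate against $\rho\,\omega(\rho)\,d\rho$, and use $\int_{\rho_0}^1\rho^{2jn+1}\omega\,d\rho\ge c\,w_{jn}/n^2$. It follows that
$$a_{n+2}(C_\varphi)^2\le\frac{Cn^2}{w_{jn}}\,I(B),\qquad I(B)=\int_{\mathbb D}|B\circ\varphi|^2|\varphi'|^2\omega\,dA.\tag{6.1}$$
In estimating $I(B)$ we may assume $\varphi(0)=0$. Indeed, composing $\varphi$ with an automorphism, and $B$ with its inverse, changes $I(B)$ by a bounded factor.

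**(a)** Proposition 7(a) with $q=0$ gives $I(B)\le Cr^{2n}$. Since $n^2/w_{jn}$ increases with $n$, (6.1) proves (a).

**(b)** Here $w_n\asymp n^{1-\alpha}$, so we need $I(B)\le Cr^{2n}n^{-1-\alpha}$. Let $\tau:U_t\to\mathbb D$ be conformal with $\tau(0)=0$. By a change of variables $I(B)=\int_K|B|^2N_\alpha\,dA$, where
$$N_\alpha(z)=\sum_{\varphi(\zeta)=z}(1-|\zeta|^2)^\alpha\le C\Big(\log\frac1{|\tau(z)|}\Big)^\alpha.$$
For $\alpha\ge1$ this inequality follows from Littlewood's inequality for $\tau\circ\varphi$. For bounded valence it follows from Schwarz's lemma.

Fix $\chi_0\in C_c^\infty(\mathbb D)$ equal to $1$ on $U_{L/2}$, and put
$$q=-\chi\tilde b-(1-\chi)\chi_0b-\frac\alpha2\,\mathbf 1_{U_t}\log\Big(1+\frac{1-|\tau|^2}t\Big).$$
The following bounds hold uniformly in $t$.

- $t\,\mathcal E(q)\le C$. For the first two terms use (2.5), (2.7) and $|b-\tilde b|\le C$ on the support of $\nabla\chi$. For the last term use conformal invariance.
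- $\operatorname{osc}_tq\le C$, because $d$ is Lipschitz and by the Schwarz–Pick lemma.
- $|\int q\,d\nu_t|\le C$, because $\int b\,d\nu_t$ does not depend on $t$.

Apply Proposition 7(a), with $t=a/n$. Since $|\tau(z)|\ge|z|$, we obtain on $K$
$$|B|^2N_\alpha\le Cr^{2n}t^{2+\alpha}d^{-2}\Big(1+\log\frac1{|z|}\Big)^\alpha.$$
Near $0\in\operatorname{int}K$, the function $d$ is bounded below independently of $t$. Hence (2.5) gives $I(B)\le Cr^{2n}t^{1+\alpha}$, as required. ∎

## 7. Proof of Theorem 3

We may assume that $E$ is nondegenerate, has connected complement and contains $0$. Let $K=\epsilon E$ with $\epsilon$ small. On $K\times K$ the Green kernel of $\mathbb D$ equals $-\log|z-w|+O(\epsilon^2)$. Hence
$$r=(1+o(1))\,\epsilon\operatorname{cap}E\qquad(\epsilon\to0),$$
and $\ell=1$ for small $\epsilon$.

Proposition 7(a) with $q=0$ and $A=1$ now has absolute constants $C$ and $n_0$. For $n\ge n_0$ it gives a Blaschke product $B$, with zeros $z_1,\dots,z_n$, such that $|B|\le Cr^n$ on $K$. For $z\in E$,
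$$\prod_{i=1}^n|z-z_i/\epsilon|=\epsilon^{-n}|B(\epsilon z)|\prod_{i=1}^n|1-\epsilon\bar z_iz|\le C(1+o(1))^n\operatorname{cap}(E)^n.$$
With $n$ fixed, take $\epsilon$ so small that the right side is at most $2C\operatorname{cap}(E)^n$. For $n<n_0$, use $Q(z)=z^n$ and $\operatorname{diam}E\le4\operatorname{cap}E$. ∎

## References

1. A. Ancona, On strong barriers and an inequality of Hardy for domains in $\mathbb R^n$, *J. London Math. Soc.* 34 (1986).
2. V. Andrievskii, On Chebyshev polynomials in the complex plane, *Acta Math. Hungar.* 152 (2017).
3. V. Andrievskii, F. Nazarov, On the Totik–Widom property for a quasidisk, arXiv:1802.06948.
4. C. Bishop, L. Carleson, J. Garnett, P. Jones, Harmonic measures supported on curves, *Pacific J. Math.* 138 (1989).
5. B. Buchecker, B. Eichinger, M. Zinchenko, Asymptotics of $L^r$ extremal polynomials for $0<r\le\infty$ on $C^{1+}$ Jordan regions, arXiv:2502.17616.
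6. J. Christiansen, B. Simon, M. Zinchenko, Widom factors and Szegő–Widom asymptotics, a review, arXiv:2112.06450.
7. J. Clifford, M. Dabkowski, Singular values and Schmidt pairs of composition operators on the Hardy space, *J. Math. Anal. Appl.* 305 (2005).
8. S. Fisher, C. Micchelli, The $n$-width of sets of analytic functions, *Duke Math. J.* 47 (1980).
9. S. Fisher, M. Stessin, The $n$-width of the unit ball of $H^q$, *J. Approx. Theory* 67 (1991).
10. J. Garnett, D. Marshall, *Harmonic Measure*, Cambridge University Press, 2005.
11. H. Hedenmalm, A. Wennman, Planar orthogonal polynomials and boundary universality in the random normal matrix model, *Acta Math.* 227 (2021).
12. L. Hörmander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, *Acta Math.* 113 (1965).
13. G. Lechner, D. Li, H. Queffélec, L. Rodríguez-Piazza, Approximation numbers of weighted composition operators, arXiv:1612.01177.
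14. D. Li, H. Queffélec, L. Rodríguez-Piazza, A spectral radius type formula for approximation numbers of composition operators, arXiv:1407.2171.
15. D. Li, H. Queffélec, L. Rodríguez-Piazza, Pluricapacity and approximation numbers of composition operators, arXiv:1809.08864.
16. E. Miña-Díaz, O. Rubin, A. Wennman, Norms of Chebyshev and Faber polynomials on curves with corners and cusps, arXiv:2509.22588.
17. O. G. Parfenov, Asymptotics of singular numbers of imbedding operators for certain classes of analytic functions, *Math. USSR-Sb.* 43 (1982), 563–571. See also *Math. Notes* 35 (1984), 386–389, and *Sb. Math.* 188 (1997), 1259–1267.
18. Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.
19. O. Rubin, Chebyshev polynomials in the complex plane and on the real line, arXiv:2411.14175.
20. H. Widom, Rational approximation and $n$-dimensional diameter, *J. Approx. Theory* 5 (1972).
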